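# Distributed Lower Bounds for Parallel Coloring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether lower bounds for local distributed algorithms constrain parallel algorithms, which see the whole input. Ghaffari, Kuhn and Uitto (FOCS 2019) gave such a transfer for massively parallel computation, assuming an unproved conjecture and restricting the algorithms to be component-stable. We prove a transfer with neither assumption for the CRCW PRAM, that is, for polynomial-size circuits of unbounded fan-in. When a randomly named graph is placed beside a suitable background graph, a circuit of depth $d$ treats it as a distributed algorithm with $2^{O(d)}$ rounds would. We use this, together with a new algorithm, to settle the parallel complexity of coloring forests: for all $3\le q\le\sqrt n$, coloring an $n$-vertex forest with $q$ colors takes depth $\Theta(\log\log_q n)$. We also show that $(\Delta+1)$-coloring and sinkless orientation need depth $\Omega(\log\log\log n)$. This bound is tight for coloring forests with $O(\Delta)$ colors. Whether it is tight for $(\Delta+1)$-coloring of general graphs remains open.

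## 1 Introduction

Suppose a forest on $n$ vertices is stored in shared memory, and polynomially many processors must color it with three colors. How many steps do they need? If every vertex knows its parent, the technique of Cole and Vishkin [CV86] gives $O(\log^* n)$ steps, as shown by Goldberg, Plotkin and Shannon [GPS88]. Without roots the task looks harder. Linial [Lin92] proved that vertices which talk only to their neighbors need $\Omega(\log n)$ rounds. Pointer jumping explores distance $R$ in $O(\log R)$ steps, so a natural guess is $\log\log n$.

But the processors are not confined to neighborhoods. They may try many hash functions and keep the one that works best on the whole input. They may let the colors of one tree depend on all the other trees. Linial's argument says nothing about such algorithms. The question of this paper is whether distributed lower bounds nevertheless apply to them.

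Ghaffari, Kuhn and Uitto [GKU19] studied this question for low-memory massively parallel computation (MPC). Roughly, they turn a distributed lower bound $T$ into a parallel lower bound $\Omega(\log T)$, under two assumptions. One is the conjecture that distinguishing one cycle from two takes logarithmically many rounds. The other is that the algorithm is *component-stable*: its output on a component ignores the other components. Czumaj, Davies and Parter [CDP21] showed that, under the conjecture, stability is a real restriction. For forests, Ghaffari, Grunau and Jin [GGJ20] gave an MPC algorithm with $O(\log\log n)$ rounds and four colors, and Grunau et al. [GLM+23] achieved three colors. These algorithms are known to be optimal only under both assumptions. An unconditional superconstant MPC lower bound for a problem in P would separate $\mathrm{NC}^1$ from P [RVW18], and we do not prove one.

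We work instead with the classical CRCW PRAM. Here Goldberg et al. [GPS88] proved $\Omega(\log n/\log\log n)$ lower bounds for 2-coloring lists and for maximal independent sets in arbitrary graphs. These bounds rest on the hardness of counting, and they do not survive the addition of a third color. We know of no published superconstant lower bound for 3-coloring forests, or for $(\Delta+1)$-coloring graphs of maximum degree $\Delta$.

(Two other lines of work concern the locality of circuits. Lower bounds for small-distance connectivity [BIP98, Ros14, COST16] treat one function with a prescribed answer, whereas a coloring circuit may choose among many answers. Anderson et al. [AMSS12] show that constant-depth circuits are local with polylogarithmic radius, provided their output is isomorphism-invariant. A coloring circuit need not be invariant, and that radius is too large for our purposes.)

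### 1.1 Formal definitions and main results

Logarithms are to base 2, and $[n]=\{1,\dots,n\}$. A *labeling* of a graph assigns a string to every pair $(v,v')$ such that $v'=v$ or $v'$ is adjacent to $v$. This covers both colorings and orientations.

**Definition 1.1 (Graph problem).** A *problem* consists of a family of graphs, closed under subgraphs and disjoint unions, and a set of *valid* labelings for each graph in the family. Both are invariant under isomorphism, and a labeling is valid if and only if it is valid on every component.

**Definition 1.2 (Circuit).** A *circuit* $\Gamma$ has AND and OR gates of unbounded fan-in, and NOT gates. It reads the adjacency matrix of a graph $G$ on $[n]$. For each $(a,a')\in[n]^2$ it outputs a string $\Gamma(G)_{a,a'}$ of at most $n^{1/10}$ bits. Its *size* is the number of wires. It *solves* a problem if these strings form a valid labeling whenever $G$ is in the family.

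All circuits have size at most $n^c$ for a constant $c$, and depth at least 1. Lower bounds hold for every $c$, with constants depending on $c$, and $n$ is assumed large. Up to uniformity, depth is equivalent to time on a CRCW PRAM with polynomially many processors and $O(\log n)$-bit words [SV84]. Our lower bounds therefore hold for such machines. For the concrete problems below they also hold with randomization (Proposition 3.1). Our upper bounds are nonuniform, and we do not optimize their size.

Our first theorem answers the opening question for every number of colors from 3 to $\sqrt n$.

**Theorem 1.3.** *For $3\le q\le\sqrt n$, the depth needed to $q$-color $n$-vertex forests is $\Theta(\log\log_q n)$. The lower bound holds even for forests of maximum degree at most $q^{10}$.*

In particular, coloring forests, and hence planar graphs, with any constant number of colors takes time $\Omega(\log\log n)$.

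The next theorem transfers any deterministic lower bound from the LOCAL model. In this model the vertices have distinct identifiers and exchange unbounded messages with their neighbors in synchronous rounds.

**Theorem 1.4.** *For every $c$ there is a constant $K$ with the following property. Suppose a circuit of size $n^c$ and depth $d$ solves a problem on $n$ vertices, and let $k=\lfloor(\log n)^{1/3}\rfloor$. Then a deterministic LOCAL algorithm with $K^d$ rounds solves the problem on all graphs of the family with at most $k$ vertices and identifiers from $[2^k]$.*

In *sinkless orientation*, the edges of a graph of maximum degree at most $\Delta$ must be oriented so that every vertex of degree $\Delta$ has an outgoing edge. This is an instance of the Lovász local lemma with events of constant size.

**Theorem 1.5.** *Each of the following problems requires depth $\Omega(\log\log\log n)$.*

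1. *Coloring forests of maximum degree at most $\Delta=2^{\lceil\sqrt{\log\log n}\rceil}$ with $O(\Delta)$ colors, for any fixed implied constant. In particular, this applies to $(\Delta+1)$-coloring.*
2. *Coloring forests of maximum degree at most $\Delta$ with $\Delta$ colors, for constant $\Delta\ge3$.*
3. *Sinkless orientation, for every sufficiently large constant $\Delta$.*

*Conversely, for every $\Delta$, forests of maximum degree at most $\Delta$ can be colored with $24\Delta$ colors in depth $O(\log\log\log n)$.*

### 1.2 Techniques: hiding a graph in a background

For a vertex $v$ of a graph $H$ and an integer $r\ge1$, the *ball* $B_r(v)$ is the set of edges with an endpoint at distance less than $r$ from $v$. A vertex can learn this ball, with its identifiers, in $r$ rounds. For a set $D$ of vertices, let $B_r(D)=\bigcup_{v\in D}B_r(v)$.

All our lower bounds come from the following statement, which assumes nothing about what the circuit computes.

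**Theorem 1.6 (Locality).** *For every $c$ there is a constant $K$ with the following property. Let $\Gamma$ have size at most $n^c$ and depth $d\le\log n/(K\log\log n)$. Let $H$ be a graph with at most $n^{1/(Kd)}$ vertices, and put $R=K^d$. Then there are*

- *a graph $G$ on $[n]$, each of whose components is isomorphic to a subgraph of $H$, and*
- *a set $\Lambda$ of at least $n/2$ isolated vertices of $G$,*

*such that a uniformly random injection $\pi:V(H)\to\Lambda$ satisfies the following with probability at least $1-n^{-1/4}$. For all equal or adjacent $v,v'\in V(H)$,*
$$\Gamma\big(G\cup\pi(H)\big)_{\pi(v),\pi(v')}=\Gamma\big(G\cup\pi(B_R(v))\big)_{\pi(v),\pi(v')}.$$

Once $G$ is fixed, the right-hand side is a distributed algorithm. Thus the global decisions of the circuit are settled by the background, and on $H$ the circuit is component-stable automatically.

The background contains many copies of certain pieces of $H$. By the switching lemma, a shallow function rarely depends on several disjoint pieces of the planted graph. We then show by induction that every gate depends only on a constant number of balls, whose radius grows by a constant factor per level. If an OR gate depended on many distant places, then so would the OR of a few of its children. Once the fan-in is reduced, there are few enough of these small ORs for a union bound.

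Planted subgraphs, the bound on sensitivity to disjoint pieces, and the reduction of fan-in come from Rossman's work on cliques and connectivity [Ros08, Ros14]. His argument for connectivity handles planted paths of length at most $\log\log n$. We need trees of logarithmic radius, which have far too many subgraphs to consider them all. We therefore follow each gate only on subgraphs described by a few balls, and shrink this class at each level.

Our algorithm, like those of [GGJ20, GLM+23], cuts the forest into parts of logarithmic diameter. Those algorithms use unrestricted computation on large neighborhoods, which a circuit cannot do. We locate the cuts by approximating a distance-discounted count of vertices, similar to the index of Katz [Kat53].

**Organization of this paper.** Section 2 proves the locality theorem. Section 3 applies it and gives the matching algorithms.

## 2 Locality of Shallow Circuits

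Section 2.1 prepares the circuit and defines the pieces. Section 2.2 builds the background. Section 2.3 contains the induction over gates, and Section 2.4 completes the proof of Theorem 1.6.

Throughout, $c$ is an integer, $H$ has $k\ge2$ vertices and edge set $E$, and $K$ is sufficiently large in terms of $c$. We set
$$m=5(c+1),\qquad \mu=2m^2,\qquad b=2^{2m},\qquad h=4cd.$$

### 2.1 Preliminaries

Rewrite $\Gamma$ with OR and NOT gates only, and count only OR gates towards depth. Replace each OR gate by a tree of OR gates of fan-in at most $\lceil n^{1/4}\rceil$ and depth at most $4c$. The result has at most $n^c$ OR gates and depth at most $h$.

The *children* of an OR gate are the functions that feed it. A *test* is the OR of $m$ children of one OR gate, with repetitions allowed. There are at most $n^c(2n^{1/4})^m$ tests. Every test and every output bit has a circuit of depth at most $h$ with at most $n^{c+1}$ gates.

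A *$p$-restriction* independently leaves each variable free with probability $p$, and otherwise sets it to a uniform bit. We use Håstad's switching lemma [Hås86] in its usual iterated form.

**Lemma 2.1 (Håstad).** *There is an absolute constant $\kappa\ge1$ such that the following holds for all $\theta\in(0,1)$ and integers $\tau\ge1$. If $F$ has a circuit of depth $h$ with $S$ gates, then under a $\theta^h$-restriction, $F$ has a decision tree of depth at most $\tau$, except with probability $S(\kappa\theta\tau)^\tau$.*

(Apply one $\theta$-restriction per level. An OR of decision trees of depth $\tau$ is a DNF of width $\tau$, so the switching lemma applies to each gate in turn.)

**Definition 2.2 (Masks and pieces).** A *mask* is a subset of $E$ that is a Boolean combination of at most $\mu$ balls of $H$, of any radii. Let $\mathcal A_t$ be the family of intersections of at most $t$ masks. A *piece* is a connected component of a mask, with its edges partitioned into *blocks* according to their membership in at most $2m$ sets from $\mathcal A_{2h+2}$.

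Here a component of an edge set always has at least one edge. Each piece has at most $b$ blocks. Let $\mathcal P$ be the set of all pieces.

**Proposition 2.3.** *Both $k$ and $|\mathcal P|$ are at most $n^{1/50}$.*

*Proof.* There are at most $k^2$ distinct balls. Hence there are at most $2^{2^\mu}k^{2\mu}\le k^a$ masks, for some $a=a(c)$, and $|\mathcal A_t|\le k^{at}$. So $|\mathcal P|\le k\cdot k^a\cdot k^{2ma(2h+2)}=k^{O(d)}$. Now use $k\le n^{1/(Kd)}$. ∎

### 2.2 The background

Take $M=\lceil n^{9/10}\rceil$ disjoint copies of every piece, all disjoint from $H$. By Proposition 2.3, they have at most $n/2$ vertices together with $H$. Name all these vertices by a uniformly random injection $\pi$ into $[n]$. Keep each block of each copy independently with probability $1/2$, and let $G$ be the graph on $[n]$ formed by the kept blocks.

For a function $f$ of graphs on $[n]$ and a set $X\subseteq E$, write
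$$f[X]=f\big(G\cup\pi(X)\big).$$

Let $T_1,\dots,T_\ell$ be vertex-disjoint pieces, and let $Y\subseteq E$ share no vertex with them. Consider $f[Y\cup X]$ as $X$ ranges over unions of blocks of these pieces. This is a Boolean function with one variable per block. We say that $f$ *engages $T_1,\dots,T_\ell$ over $Y$* if this function depends on at least one block of every $T_j$. We omit $Y$ when it is empty.

If the function depends on blocks of only some of the pieces, then $f$ engages exactly those pieces over $Y$, since the blocks of the others can be left out.

**Lemma 2.4.** *Let $T_1,\dots,T_\ell$ be vertex-disjoint pieces, with $1\le\ell\le\mu$. Let $V_0\subseteq V(H)$ avoid them, and let $Y$ be a set of edges within $V_0$. Let $f$ be a test or an output bit, chosen as a function of $\pi|_{V_0}$. Then $f$ engages $T_1,\dots,T_\ell$ over $Y$ with probability at most $n^{-\ell/2}$.*

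*Proof.* Condition on $\pi|_{V_0}$, which fixes $f$ and $\pi(Y)$. Regard $T_j$ itself as one more copy of the piece $T_j$, and call it the *special* copy. The remaining edges of $H$ play no role.

The names form a uniform injection, so permuting the $M+1$ copies of $T_j$ does not change their distribution. We may therefore name all the copies first, and then choose the special copy of each $T_j$ uniformly and independently.

Fix the names. Then $f$ becomes a function $F$ with one variable for each block of each copy, and its circuit is no larger or deeper than before. Let $\eta$ be the probability of the following event: after all nonspecial variables are set uniformly, $F$ depends on every special copy. It suffices to show $\eta\le n^{-\ell/2}$.

Put
$$\tau=\lceil(\log n)/10\rceil,\qquad \theta=2^{-10(c+1+\mu)}/(\kappa\tau),\qquad p=\theta^h.$$
Since $d\le\log n/(K\log\log n)$, we have $p^{-b}\le n^{1/10}$. Draw a $p$-restriction $\rho$ independently of the choice of special copies, and let $\mathcal E$ be the event that $F|_\rho$ depends on every special copy.

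We first bound $\Pr[\mathcal E]$ from below. Whichever copies are special, all their variables are free with probability at least $p^{b\ell}$. Condition on this, and set the other free variables uniformly. The nonspecial variables are now independent uniform bits, so with probability $\eta$ the resulting function depends on every special copy. In that case so does $F|_\rho$. Hence $\Pr[\mathcal E]\ge p^{b\ell}\eta$.

For the upper bound, Lemma 2.1 shows that $F|_\rho$ has a decision tree of depth $\tau$, except with probability $n^{c+1}(\kappa\theta\tau)^\tau\le n^{-\mu}$. It then depends on at most $2^\tau\le2n^{1/10}$ variables. The special copies are independent of $\rho$ and of each other, so
$$\Pr[\mathcal E]\le n^{-\mu}+\big(2n^{1/10}/M\big)^\ell.$$

Combining the two bounds gives $\eta\le n^{\ell/10}\big(n^{-\ell}+(2n^{-4/5})^\ell\big)\le n^{-\ell/2}$. ∎

Call the outcome $(G,\pi)$ *good* if the following two conditions hold.

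**(G1)** No test engages $\ell$ vertex-disjoint pieces with $m\le\ell\le\mu$.

**(G2)** Let $v,v'$ be equal or adjacent, and let $Y$ be empty or the edge set of a piece. Then no output bit of the pair $(\pi(v),\pi(v'))$ engages, over $Y$, between 1 and $\mu$ vertex-disjoint pieces that avoid $V(Y)\cup\{v,v'\}$.

**Lemma 2.5.** *The outcome is good with probability at least $1-n^{-1/4}$.*

*Proof.* By Lemma 2.4 and Proposition 2.3, (G1) fails with probability at most
$$n^c(2n^{1/4})^m\sum_{\ell\ge m}\big(|\mathcal P|\,n^{-1/2}\big)^\ell\le2^{m+1}n^{c-m/5}=O(1/n).$$
For (G2), apply Lemma 2.4 with $V_0=V(Y)\cup\{v,v'\}$. The failure probability is at most
$$k^2\,n^{1/10}\,(|\mathcal P|+1)\sum_{\ell\ge1}\big(|\mathcal P|\,n^{-1/2}\big)^\ell=O(n^{-0.32}).\qquad∎$$

### 2.3 Locality of gates

Fix a good outcome. No further probability is used in this subsection.

**Definition 2.6 (Local function).** A function $f$ is *$(t,r)$-local* if there is a set $D$ of at most $m$ vertices of $H$, its *centers*, such that $f[X]=f[X']$ whenever $X,X'\in\mathcal A_t$ agree on $B_r(D)$.

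This property is preserved by negating $f$, by decreasing $t$, and by increasing $r$.

**Lemma 2.7.** *Let $t\le2h$. If all children of an OR gate $g$ are $(t+2,r)$-local, then $g$ is $(t,(4m^2+1)r)$-local.*

*Proof.* Put $L=4m^2r=2\mu r$. Call a vertex $u$ a *pivot* if there are $P,P'\in\mathcal A_{t+1}$ that differ only inside $B_r(u)$ and satisfy $g[P]=0$ and $g[P']=1$. Let $C$ be a maximal set of pivots at pairwise distances greater than $L$. We show that $C$ can serve as the set of centers.

**Claim 2.8.** *$|C|<m$.*

*Proof.* Suppose $u_1,\dots,u_m\in C$ are distinct, with witnessing pairs $P_j,P_j'$. Choose a child $g_j$ with $g_j[P_j']=1$, and let $D_j$ be its set of centers. Consider the test $f=g_1\vee\dots\vee g_m$. All children of $g$ vanish at $P_j$, so $f[P_j]=0$ and $f[P_j']=1$ for every $j$.

Let
$$U=\bigcup_{j=1}^m\big(B_r(u_j)\cup B_r(D_j)\big).$$
This is a union of at most $m(m+1)\le\mu$ balls, so it is a mask with at most $\mu$ components. For $P\in\mathcal A_{t+1}$, the sets $P$ and $P\cap U$ lie in $\mathcal A_{t+2}$ and agree on every $B_r(D_j)$. Hence $f[P\cap U]=f[P]$.

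Each ball in $U$ is connected and has diameter at most $2r$. So two vertices in one component of $U$ are at distance at most $2\mu r=L$. The balls $B_r(u_j)$ are nonempty because $P_j\ne P_j'$. They therefore lie in $m$ different components.

Turn the components of $U$ into pieces using the $2m$ sets $P_j,P_j'$. The sets $P_j\cap U$ and $P_j'\cap U$ are unions of blocks. They differ only in the component of $u_j$, and $f$ takes different values on them. Thus $f$ engages between $m$ and $\mu$ vertex-disjoint pieces, contradicting (G1). ∎

**Claim 2.9.** *Let $B=B_{L+r}(C)$. Then $g[X]=g[X\cap B]$ for every $X\in\mathcal A_t$.*

*Proof.* Suppose not. Write $\{Z,Z'\}=\{X,X\cap B\}$ with $g[Z]=0$ and $g[Z']=1$. Choose a child that equals 1 at $Z'$, and let $w_1,\dots,w_s$ be its centers. Put $S_i=B_r(\{w_1,\dots,w_i\})$. Let $Z_i$ agree with $Z'$ on $S_i$ and with $Z$ elsewhere.

Then $Z_i$ is either $X\cap(B\cup S_i)$ or $X\cap(B\cup(E\setminus S_i))$. By Claim 2.8 these expressions use at most $2m$ balls besides $X$, so $Z_i\in\mathcal A_{t+1}$.

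We have $g[Z_0]=0$. The chosen child equals 1 at $Z_s$ by locality, so $g[Z_s]=1$. Hence $g[Z_{i-1}]=0$ and $g[Z_i]=1$ for some $i$, and $w_i$ is a pivot.

By maximality, $w_i$ is within distance $L$ of $C$, so $B_r(w_i)\subseteq B$. But $Z$ and $Z'$ agree on $B$. This gives $Z_{i-1}=Z_i$, a contradiction. ∎

The two claims prove the lemma. ∎

**Lemma 2.10.** *Every output bit is $(2,(4m^2+1)^h)$-local.*

*Proof.* An input variable sees at most one edge of $H$, so it is $(2h+2,1)$-local. By Lemma 2.7 and induction, a gate of depth $i$ is $(2(h-i)+2,(4m^2+1)^i)$-local. ∎

### 2.4 Locality of outputs

It remains to show that the centers far from $v$ do not affect the output at $v$.

*Proof of Theorem 1.6.* Fix a good outcome and equal or adjacent vertices $v,v'$. Let $f$ be an output bit of the pair $(\pi(v),\pi(v'))$. Put $r=(4m^2+1)^h$, and let $D$ be the set of centers given by Lemma 2.10. Since $K$ is large, $R=K^d>2(m+1)r$.

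Let $U=B_r(v)\cup B_r(D)$ and $W=B_R(v)$. Both are masks, so locality gives
$$f[E]=f[U]\qquad\text{and}\qquad f[W]=f[U\cap W].$$

Let $Y$ be the component of $U$ containing $v$, or $Y=\emptyset$ if $v$ is isolated. The other components of $U$ avoid both $v$ and $v'$. Every vertex of $Y$ is within distance $2(m+1)r$ of $v$, so $Y\subseteq W$.

Turn the other components into pieces using the set $W$. Each of $U$ and $U\cap W$ consists of $Y$ and some blocks of these pieces. If $f[U]\ne f[U\cap W]$, then $f$ engages at least one of the pieces over $Y$, contradicting (G2). Therefore $f[E]=f[W]$, which is the required equality.

Finally, by Lemma 2.5 and averaging, we can fix the names of the copies and the kept blocks so that the outcome is still good with probability at least $1-n^{-1/4}$. This fixes $G$. Let $\Lambda$ be the set of names not used by the copies. These are isolated in $G$, there are at least $n/2$ of them, and $\pi|_{V(H)}$ is now a uniform injection into $\Lambda$. ∎

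## 3 Parallel Coloring

In Section 3.1 we turn circuits into distributed algorithms and prove Theorem 1.4. Sections 3.2 and 3.3 prove the two halves of Theorem 1.3. Section 3.4 proves Theorem 1.5.

### 3.1 From circuits to distributed algorithms

We first record the standard removal of randomness [Adl78, AB84]. It applies to colorings and to sinkless orientation.

**Proposition 3.1.** *Suppose validity can be checked in constant depth and polynomial size. If a randomized circuit of depth $d$ succeeds with probability at least $1/2$ on every graph of the family, then a deterministic polynomial-size circuit of depth $d+O(1)$ solves the problem.*

*Proof.* Run $n^2$ independent copies and output the first valid labeling. There are fewer than $2^{n^2}$ graphs, so one choice of coins works for all of them. ∎

An *$R$-round rule* over $\Lambda$ computes the label of $(v,v')$ from the names of $v$ and $v'$ and the named ball $B_R(v)$, where names are distinct elements of $\Lambda$.

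**Proposition 3.2.** *In the setting of Theorem 1.6, suppose $\Gamma$ solves a problem whose family contains $H$. Then some $R$-round rule over $\Lambda$ labels $H$ validly with probability at least $1-n^{-1/4}$ under uniformly random names.*

*Proof.* Use the rule $\Gamma(G\cup\pi(B_R(v)))_{\pi(v),\pi(v')}$. The graph $G\cup\pi(H)$ is in the family, so $\Gamma$ labels it validly, and hence labels $\pi(H)$ validly. By Theorem 1.6, the rule agrees with this labeling with the stated probability. ∎

The rule may depend on $H$. To get one rule for all small graphs, we put them all into $H$. We then fix the names by a union bound, as in the derandomization of Chang, Kopelowitz and Pettie [CKP19].

*Proof of Theorem 1.4.* If $d>\log\log n$, then $K^d>k$. Each vertex can then learn its component and output its part of a canonical valid labeling. So assume $d\le\log\log n$.

Let $H$ be the disjoint union of all graphs of the family with vertex set $[j]$, for $j\le k$. It has at most $2^{2k^2}\le n^{1/(Kd)}$ vertices. Take the rule from Proposition 3.2. Its output on a summand depends only on the names in that summand. So for each graph of the family with at most $k$ vertices, it fails with probability at most $n^{-1/4}$ under random names.

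Choose a uniformly random injection $\sigma:[2^k]\to\Lambda$, and give the vertex with identifier $i$ the name $\sigma(i)$. There are at most $2^{2k^2}<n^{1/4}$ graphs whose vertex set consists of at most $k$ identifiers. Hence some $\sigma$ makes the rule correct on all such graphs in the family. ∎

### 3.2 Lower bound for forests

Theorem 1.4 gives only a triply logarithmic bound here, so we use the full range of Theorem 1.6. As in Linial's proof [Lin92], we apply a rule for trees to a graph of high girth. We need the theorem of Erdős [Erd59] with explicit parameters.

**Lemma 3.3.** *For $q,g\ge3$ there is a graph with at most $q^{5(g+1)}$ vertices, maximum degree at most $q^{10}$, girth greater than $g$, and chromatic number greater than $q$.*

*Proof.* Let $\delta=q^5$ and $N=\delta^{g+1}$. Take a random graph on $N$ vertices with edge probability $\delta/N$. The expected number of cycles of length at most $g$ is at most $N/\delta$. So is the expected number of vertices of degree greater than $\delta^2$. Delete the latter vertices and one vertex from each short cycle. With probability at least $1-4/\delta$, at least $N/2$ vertices remain.

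An independent set of size $\lceil N/(2q)\rceil$ exists with probability at most $2^Ne^{-\delta N/(16q^2)}<1/2$. So for some outcome, at least $N/2$ vertices remain and every independent set has fewer than $N/(2q)$ vertices. ∎

*Proof of the lower bound in Theorem 1.3.* Let a circuit of depth $d$ color forests of maximum degree at most $q^{10}$ with $q$ colors. We may assume $d\le\log n/(K\log\log n)$ and $K\ge5$. Put $R=K^d$, and suppose that
$$q^{60R}\le n^{1/(Kd)}.\tag{1}$$

Let $J$ be the graph of Lemma 3.3 with $g=2R+1$. It has at most $q^{20R}$ vertices. For each edge $uv$ of $J$, the subgraph $H_{uv}=B_R(u)\cup B_R(v)$ is a tree, by the girth bound. The balls of radius $R$ around $u$ and $v$ are the same in $H_{uv}$ as in $J$.

Let $H$ be the disjoint union of the trees $H_{uv}$. It has at most $q^{60R}$ vertices, so Proposition 3.2 gives a rule for $H$. Apply this rule to $J$, with uniformly random distinct names from $\Lambda$.

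For each edge $uv$, the pair of outputs at $u$ and $v$ has the same distribution as in $H_{uv}$. So these outputs are distinct elements of $[q]$, except with probability $n^{-1/4}$. By (1), $J$ has fewer than $n^{1/4}$ edges. Some choice of names therefore gives a proper $q$-coloring of $J$, which is impossible.

Thus (1) fails. This means $60dK^{d+1}>\log_qn$, and so $d=\Omega(\log\log_qn)$. ∎

### 3.3 Upper bound for forests

Fix $\lambda>1$ and a forest $F$ on $[n]$ whose components have at most $N\le n$ vertices. For an edge $xy$, define
$$W(x,y)=\sum_w\lambda^{-\mathrm{dist}(y,w)},\qquad \rho(x,y)=\frac{W(x,y)}{W(y,x)},$$
where $w$ ranges over the component of $y$ in $F-xy$. Thus $\rho(x,y)$ compares the weight ahead of the edge with the weight behind it.

Also let $\phi(x)=\sum_w\lambda^{-\mathrm{dist}(x,w)}$, summed over the component of $x$ in $F$. Note that $1\le\phi(x)\le N$.

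**Proposition 3.4.**

1. *If $x,y,z$ is a path, then $\rho(y,z)\le\lambda^2\rho(x,y)$.*
2. *For $A>0$, a vertex $y$ has at most $A\lambda+1$ neighbors $z$ with $\rho(z,y)\le A$.*
3. *For an edge $xy$ with $\rho=\rho(x,y)$, we have $\phi(y)/\phi(x)=(\lambda\rho+1)/(\lambda+\rho)$.*

*Proof.* We have $W(x,y)=1+\lambda^{-1}\sum_zW(y,z)$, where $z$ ranges over the neighbors of $y$ other than $x$. In particular $W(y,z)\le\lambda W(x,y)$, and likewise $W(y,x)\le\lambda W(z,y)$. This gives Part 1.

For Part 2, suppose there are $s$ such neighbors, and let $z$ minimize $W(y,z)$ among them. Then $W(z,y)\ge(s-1)W(y,z)/\lambda$, so $s-1\le A\lambda$.

Part 3 follows from $\phi(x)=W(y,x)+W(x,y)/\lambda$ and the symmetric identity for $\phi(y)$. ∎

We use approximate counting [Sto85, AB84]: for every constant $\varepsilon>0$, polynomial-size circuits of constant depth can estimate the number of ones in a string within a factor $1\pm\varepsilon$. We also use freely that any function of $O(\log n)$ bits has constant depth and polynomial size.

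**Proposition 3.5.** *Let $t=2+\lceil\log_\lambda(1000N)\rceil$. All values $W(x,y)$ can be estimated within $1\%$ in depth $O(\log t)$.*

*Proof.* Compute all distances up to $t$ by repeated squaring. A vertex $w$ contributes to $W(x,y)$ exactly when it is closer to $y$ than to $x$. Consider the sum of $\lfloor1000N\lambda^{-\mathrm{dist}(y,w)}\rfloor$ over these $w$. Only distances below $t$ give nonzero terms. There are at most $N$ terms and $W(x,y)\ge1$, so the sum lies between $999N\,W(x,y)$ and $1000N\,W(x,y)$. Write each term in unary and count the ones within $0.5\%$. ∎

The resulting estimates of $\rho$ are correct within a factor $1.03$.

**Lemma 3.6.** *Forests on $[n]$ whose components have at most $N$ vertices can be 3-colored in depth $O(\log\log N+\log^*n)$.*

*Proof.* Take $\lambda=1.05$. Call an edge *$A$-balanced* if its value of $\rho$ lies in $[1/A,A]$. Let $Z$ be the set of edges whose estimated $\rho$ lies in $[1/1.4,1.4]$. Every $1.3$-balanced edge is in $Z$, and every edge of $Z$ is $1.5$-balanced. Let $F'$ be the subgraph of $F$ induced by the endpoints of $Z$.

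**Claim 3.7.** *$F'$ has maximum degree at most 2.*

*Proof.* Let $yz$ be an edge of $F'$ outside $Z$. There is a path $x,y,z$ with $xy\in Z$, so $\rho(y,z)\le1.5\lambda^2$ by Proposition 3.4(1). The same holds for $\rho(z,y)$. Thus all edges of $F'$ are $1.5\lambda^2$-balanced. Proposition 3.4(2) bounds the degree by $1.5\lambda^3+1<3$. ∎

A maximal independent set $I$ of $F'$ can be found in $O(\log^*n)$ rounds with $O(\log n)$-bit states [CV86, GPS88]. Since the degree is at most 2, each round has constant depth. As $F'$ is induced, $I$ is independent in $F$.

**Claim 3.8.** *Every path in $F-I$ has length $O(\log N)$.*

*Proof.* No two consecutive edges of the path are $1.3$-balanced. Otherwise their three vertices would lie in $F'$. The middle one would have no other neighbor in $F'$, so by maximality $I$ would contain one of the three.

Let $\rho_1,\rho_2,\dots$ be the values of $\rho$ along the path. We claim that $\rho_i\le1.1$ implies $\rho_{i+1}<1/1.1$. If not, Proposition 3.4(1) puts both values in $[1/(1.1\lambda^2),\,1.1\lambda^2]$. Since $1.1\lambda^2<1.3$, both edges would be $1.3$-balanced.

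The path therefore consists of an initial part with $\rho>1.1$, at most one further edge, and a final part with $\rho<1/1.1$. By Proposition 3.4(3), $\phi$ grows by a factor of at least $1.002$ along each edge of the initial part. It shrinks by at least that factor along each edge of the final part. Since $1\le\phi\le N$, both parts have length $O(\log N)$. ∎

We can now compute all distances in $F-I$ in depth $O(\log\log N)$. Color each vertex of $F-I$ by the parity of its distance to the smallest vertex of its component. Give $I$ the third color. ∎

*Proof of the upper bound in Theorem 1.3.* If $q<\log^3n$, then $\log\log_qn=\Theta(\log\log n)$, and Lemma 3.6 with $N=n$ suffices.

Otherwise take $\lambda=q^{1/4}$. Proposition 3.5 estimates the weights in depth $O(\log\log_qn)$. Orient each edge towards the side of larger estimated weight, breaking ties by name. If $y$ points to $z$, then $\rho(z,y)\le2$. By Proposition 3.4(2), all out-degrees are at most $s=\lfloor2\lambda+1\rfloor$.

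We finish with one step of Linial's color reduction [Lin92]. There are sets $S_1,\dots,S_n$ in a ground set of size $O(s^2\log n)\le q$ such that none is contained in the union of $s$ others. Vertex $y$ takes the smallest element of $S_y$ that lies in no $S_z$ with $z$ an out-neighbor of $y$. This gives a proper coloring and takes constant depth. ∎

### 3.4 Palettes that depend on the degree

We use the following lower bounds for deterministic LOCAL algorithms on $k$-vertex graphs of maximum degree at most $\Delta$, with identifiers polynomial in $k$.

- Coloring trees with $O(\Delta)$ colors takes $\Omega(\min\{\log\Delta/\log\log\Delta,\ \log_\Delta k\})$ rounds. This is the recent theorem of Balliu et al. [BBD+26].
- Coloring trees with $\Delta$ colors for constant $\Delta\ge3$, and sinkless orientation for large constant $\Delta$, take $\Omega(\log k)$ rounds [BFH+16, CKP19].

*Proof of Theorem 1.5.* Let $k=\lfloor(\log n)^{1/3}\rfloor$. For each of the three problems, the bounds above give $(\log\log n)^{\Omega(1)}$ rounds. By Theorem 1.4, $K^d$ is at least this large. Hence $d=\Omega(\log\log\log n)$.

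For the converse, put each vertex into one of $8\Delta$ classes, uniformly and independently. A given vertex lies in at most $(4\Delta)^{s-1}$ subtrees with $s$ vertices. Indeed, such a subtree is described by one of at most $4^{s-1}$ ordered rooted trees and a choice of neighbor for each of its edges. So the probability that some $s$-vertex subtree lies within one class is at most $n2^{-(s-1)}$.

With probability at least $1/2$, then, every class induces components of size $O(\log n)$. Delete the edges between classes, and apply Lemma 3.6 with $N=O(\log n)$. Color each vertex by its class together with the color it receives. This uses $24\Delta$ colors and depth $O(\log\log\log n)$. Proposition 3.1 removes the randomness. ∎

## References

[Adl78] L. Adleman. Two theorems on random polynomial time. FOCS 1978.

[AB84] M. Ajtai and M. Ben-Or. A theorem on probabilistic constant depth computations. STOC 1984.

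[AMSS12] M. Anderson, D. van Melkebeek, N. Schweikardt and L. Segoufin. Locality from circuit lower bounds. SIAM J. Comput., 2012.

[BBD+26] A. Balliu, S. Brandt, F. d'Amore, K. Kashyap, F. Kuhn, Y. Maus, D. Olivetti, G. Schmid and J. Suomela. A lower bound for distributed vertex coloring. arXiv:2612.21181, 2026.

[BFH+16] S. Brandt, O. Fischer, J. Hirvonen, B. Keller, T. Lempiäinen, J. Rybicki, J. Suomela and J. Uitto. A lower bound for the distributed Lovász local lemma. STOC 2016.

[BIP98] P. Beame, R. Impagliazzo and T. Pitassi. Improved depth lower bounds for small distance connectivity. Comput. Complexity, 1998.

[CDP21] A. Czumaj, P. Davies and M. Parter. Component stability in low-space massively parallel computation. PODC 2021.

[CKP19] Y.-J. Chang, T. Kopelowitz and S. Pettie. An exponential separation between randomized and deterministic complexity in the LOCAL model. SIAM J. Comput., 2019.

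[COST16] X. Chen, I. Oliveira, R. Servedio and L.-Y. Tan. Near-optimal small-depth lower bounds for small distance connectivity. STOC 2016.

[CV86] R. Cole and U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. Inform. Control, 1986.

[Erd59] P. Erdős. Graph theory and probability. Canad. J. Math., 1959.

[GGJ20] M. Ghaffari, C. Grunau and C. Jin. Improved MPC algorithms for MIS, matching, and coloring on trees and beyond. DISC 2020.

[GKU19] M. Ghaffari, F. Kuhn and J. Uitto. Conditional hardness results for massively parallel computation from distributed lower bounds. FOCS 2019.

[GLM+23] C. Grunau, R. Latypov, Y. Maus, S. Pai and J. Uitto. Conditionally optimal parallel coloring of forests. DISC 2023; arXiv:2308.00355.

[GPS88] A. Goldberg, S. Plotkin and G. Shannon. Parallel symmetry-breaking in sparse graphs. SIAM J. Discrete Math., 1988.

[Hås86] J. Håstad. Almost optimal lower bounds for small depth circuits. STOC 1986.

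[Kat53] L. Katz. A new status index derived from sociometric analysis. Psychometrika, 1953.

[Lin92] N. Linial. Locality in distributed graph algorithms. SIAM J. Comput., 1992.

[Ros08] B. Rossman. On the constant-depth complexity of k-clique. STOC 2008.

[Ros14] B. Rossman. Formulas vs. circuits for small distance connectivity. STOC 2014; arXiv:1312.0355.

[RVW18] T. Roughgarden, S. Vassilvitskii and J. Wang. Shuffles and circuits (on lower bounds for modern parallel computation). J. ACM, 2018.

[Sto85] L. Stockmeyer. On approximation algorithms for #P. SIAM J. Comput., 1985.

[SV84] L. Stockmeyer and U. Vishkin. Simulation of parallel random access machines by circuits. SIAM J. Comput., 1984.
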